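\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spa}{span}

\begin{document}
\title{Return sets of hypercyclic operators on arbitrary Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a question of Shkarin. Let $(\varphi_n)$ be positive and non-increasing. Every separable infinite-dimensional Banach space carries an operator with an orbit whose return sets $A$ to non-empty open sets all satisfy $\sum_{n\in A}\varphi_n=+\infty$ if and only if $\sum\varphi_n^{3/2}=+\infty$. Likewise, every such space carries an $(m_k)$-hypercyclic operator if and only if $\sum(k/m_k)^2<+\infty$. For complex spaces with a Schauder basis, the exact conditions become $\sum\varphi_n=+\infty$ and $k/m_k\to0$.
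\end{abstract}

\maketitle

\section{Introduction and notations}
Throughout, $\N=\{1,2,\dots\}$, the scalar field $\K$ is $\mathbb R$ or $\mathbb C$, and operators are linear and bounded. Given an operator $T$ on a Banach space $X$, a vector $x$ and a set $U\subset X$, we consider the return set
\[
N(x,U)=\{n\in\N:\ T^nx\in U\}.
\]
The vector $x$, and then also the operator $T$, is \textit{hypercyclic} if $N(x,U)$ is infinite for all non-empty open sets $U$. When all these sets have positive lower density one speaks of \textit{frequent hypercyclicity} \cite{BG}, and when they have positive upper density, of \textit{$\mathcal U$-frequent hypercyclicity} \cite{Sh}.

Ansari \cite{An} and Bernal-Gonz\'alez \cite{Be} proved that hypercyclic operators exist on every separable infinite-dimensional Banach space. Frequently hypercyclic ones exist on separable complex spaces with an unconditional Schauder decomposition \cite{RFGP}, but not in general.

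\begin{theorem}[Shkarin \cite{Sh}]\label{shk}
A separable complex hereditarily indecomposable Banach space supports no $\mathcal U$-frequently hypercyclic operator.
\end{theorem}

One would therefore like to know how large the return sets can be made when nothing is known about the space. Two scales are available to measure this. Let $\Psi$ be the set of non-increasing positive sequences $\varphi=(\varphi_n)$ with $\sum\varphi_n=+\infty$.

\begin{definition}[\cite{Sh}]
Let $\varphi\in\Psi$. The operator $T$ is \textit{$\Omega_\varphi$-hypercyclic} if, for some $x\in X$, we have $\sum_{n\in N(x,U)}\varphi_n=+\infty$ for all non-empty open sets $U$.
\end{definition}

\begin{definition}[\cite{BM}]
Let $(m_k)$ be an increasing sequence of positive numbers. The operator $T$ is \textit{$(m_k)$-hypercyclic} if, for some $x\in X$ and all non-empty open sets $U$, the set $N(x,U)$ can be enumerated as an increasing sequence $(n_k)$ with $n_k=O(m_k)$.
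\end{definition}

For $m_k=k^q$ this is the $q$-frequent hypercyclicity of Gupta and Mundayadan \cite{GM}. It also covers the $\rho$-frequent hypercyclicity recently studied by Carroll and Gilmore \cite{CG}. These papers give sufficient criteria and examples on classical spaces, mostly weighted shifts. Bayart and Matheron \cite{BM} constructed non weakly mixing $(m_k)$-hypercyclic operators on $\ell^1$ whenever $k/m_k\to0$.

Shkarin asked \cite[Question 3]{Sh} \textit{for which $\varphi\in\Psi$ every separable infinite-dimensional Banach space supports an $\Omega_\varphi$-hypercyclic operator}. The theorem of Ansari and Bernal-Gonz\'alez settles the case $\inf\varphi_n>0$. Theorem \ref{shk} rules out no single $\varphi$, because each $\varphi\in\Psi$ has a divergent sum over some set of density zero. We know of no published answer to the question. We solve it completely, over both fields, together with its analogue for the second scale. The necessary and sufficient conditions are the following (Theorems \ref{main} and \ref{basis}).
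\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{l|c|c}
\text{Existence on}&\Omega_\varphi\text{-hypercyclic operator}&(m_k)\text{-hypercyclic operator}\\ \hline
\text{all separable spaces}&\sum\varphi_n^{3/2}=+\infty&\sum (k/m_k)^2<+\infty\\
\text{all complex spaces with a basis}&\text{every }\varphi\in\Psi&k/m_k\to0
\end{array}
\]
Here all spaces are infinite-dimensional. For instance, $\varphi_n=n^{-\alpha}$ is possible on all spaces exactly when $\alpha\le2/3$, and $m_k=k^q$ exactly when $q>3/2$.

In Section \ref{s2} we build orbits with prescribed return times for exponentials of weighted shifts. In Section \ref{s3} we place such shifts on Banach spaces, which gives the existence statements. Section \ref{s4} contains the matching estimate for $2$-summing perturbations of scalar operators. Finally, Section \ref{s5} constructs a space on which this estimate applies to every hypercyclic operator.

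We write $|c|$ for the Euclidean norm of a scalar sequence $c$. We refer to \cite{DJT} for Dvoretzky's theorem and the basic properties of $2$-summing operators. The letter $C$ denotes constants which may change from line to line.

\section{Construction of an orbit with many returns}\label{s2}
Let us call a positive sequence $(v_k)_{k\ge1}$ \textit{regular} if it is non-increasing, tends to $0$, and $(kv_k)$ is non-decreasing. We always set $v_0=v_1$. Two elementary lemmas reduce our problems to regular sequences.

\begin{lemma}\label{reg}
Let $(a_k)$ be a non-negative null sequence which is either non-increasing or of the form $(k/m_k)$ with $(m_k)$ increasing. Then $a_k\le v_k$ for some regular sequence $v$. If $a\in\ell^2$, we can take $v\in\ell^2$.
\end{lemma}

\begin{proof}
Put $a_k^*=\sup_{j\ge k}a_j$. The Ces\`aro means of $(a_k^*+1/k)$ form a regular majorant of $a$. By Hardy's inequality, it remains to check that $a^*\in\ell^2$ when $a=(k/m_k)\in\ell^2$. Since $a_k\ge a_{2^l}/2$ for $2^{l-1}<k\le2^l$, we have $\sum2^la_{2^l}^2<+\infty$. Since $a_k\le2a_{2^l}$ for $2^l\le k<2^{l+1}$, we get
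\[
\sum_k (a_k^*)^2\le4\sum_i2^i\sum_{l\ge i}a_{2^l}^2\le8\sum_l2^la_{2^l}^2<+\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{phi}
Let $\varphi\in\Psi$.
\begin{enumerate}
\item There is an increasing sequence $(m_k)$ with $k/m_k\to0$ such that $\sum\varphi_{n_k}=+\infty$ whenever $n_k=O(m_k)$. If $\sum\varphi_n^{3/2}=+\infty$, we can require $\sum(k/m_k)^2<+\infty$.
\item If $\sum\varphi_n^{3/2}<+\infty$, then $\sum\varphi_{n_k}<+\infty$ for every increasing sequence of positive integers $(n_k)$ with $\sum(k/n_k)^2<+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $\varphi_1=1$. Set $d_n=\varphi_n^{1/2}/\sum_{i\le n}\varphi_i^{3/2}$ if $\sum\varphi_n^{3/2}=+\infty$, and $d_n=1/\sum_{i\le n}\varphi_i$ otherwise. Then $(d_n)$ decreases from $1$ to $0$. By the Abel--Dini theorem $\sum d_n\varphi_n=+\infty$, and $d\in\ell^3$ in the first case.

Let $D_n=d_1+\dots+d_n$ and $m_k=\min\{n:D_n\ge k\}$. This sequence is increasing and $k/m_k\le D_{m_k}/m_k\to0$. We have $\sum_{m_k\le n<m_{k+1}}d_n\le2$, hence $\sum\varphi_{m_k}=+\infty$. By monotonicity, $\sum_k\varphi_{m_{lk}}=+\infty$ for each $l\in\N$. Moreover $D_{l(m_k-1)}\le lD_{m_k-1}<lk$, so $m_{lk}>l(m_k-1)$. Thus $n_k=O(m_k)$ implies $n_k\le m_{lk}$ for some $l$ and all $k\ge2$, and $\sum\varphi_{n_k}=+\infty$.

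If $d\in\ell^3$, we group the indices $k$ with $2^{j-1}<m_k\le2^j$ and obtain
\[
\sum_k(k/m_k)^2\le4\sum_j2^j(D_{2^j}/2^j)^3.
\]
This is finite by Hardy's inequality and Cauchy condensation.

(2) Let $c_j=\#\{k:2^j\le n_k<2^{j+1}\}$. The sum of $k^2$ over these indices is at least $c_j^3/3$, so $\sum4^{-j}c_j^3<+\infty$. H\"older's inequality gives
\[
\sum_k\varphi_{n_k}\le\sum_jc_j\varphi_{2^j}\le\Big(\sum_j4^{-j}c_j^3\Big)^{1/3}\Big(\sum_j2^j\varphi_{2^j}^{3/2}\Big)^{2/3}<+\infty.\qedhere
\]
\end{proof}

We now fix a regular sequence $v$ with $v_1=1$ and set $r_k=k/v_k$. Then $(r_k/k)$ is non-decreasing and $(r_k/k^2)$ is non-increasing. In particular $k\le r_k\le k^2$ and
\begin{equation}\label{rk}
k\min\big(r_n/r_k,\sqrt{r_n/r_k}\big)\le n\qquad(k,n\ge1).
\end{equation}
For $j\ge1$, let $N_j$ be the largest power of $2$ with $r_{N_j}\le4^j$, and let $L_j=4^j/N_j$. We have $2^j\le N_j\le4^j$. So $L_j$ is an integer, $L_j\le2^j$, and $L_j\ge1/v_{N_j}\to+\infty$. The return times will be taken in
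\[
\Lambda=\bigcup_{j\ge1}\Lambda_j,\qquad\Lambda_j=\{4^j+iL_j:\ 0\le i<N_j\}\subset[4^j,2\cdot4^j).
\]
A point of $\Lambda_j$ is at distance at least $4^j/2$ from $(\Lambda\cup\{0\})\setminus\Lambda_j$. Hence it is at distance at least $L_j$ from every other point of $\Lambda\cup\{0\}$.

For an entire function $f$ and $A>0$ we put
\[
[f]_A=\sup_{n\ge1}\ e^{-An}\max_{|z|\le r_n}|f(z)|,
\]
so that $[fg]_{A+A'}\le[f]_A[g]_{A'}$. Our building blocks are the functions
\[
s_j(z)=\frac{2R}{az}\cos\big(a\sqrt{1+z/R}\big),\qquad\text{where } R=4^{j+1},\quad a=8\pi N_j-\frac\pi2.
\]
Since the cosine is even and $\cos a=0$, they are entire, with real Taylor coefficients.

\begin{lemma}\label{bump}
We have $[s_j]_{14}\le3$, and $s_j\to1$ uniformly on compact sets. Moreover, there is an absolute constant $C$ such that
\[
[s_j(\,\cdot+\mu-\lambda)]_{14}\le C|\mu-\lambda|^{-1/4}\qquad(\lambda\in\Lambda_j,\ \mu\in\Lambda\cup\{0\},\ \mu\ne\lambda).
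\]
\end{lemma}

\begin{proof}
For $|z|<R$ we can write
\begin{equation}\label{sin}
s_j(z)=\frac{2R}{az}\sin\Big(a\big(\sqrt{1+z/R}-1\big)\Big).
\end{equation}
As $L_j/\pi\le2R/a\le L_j$ and $L_j\to+\infty$, this gives $s_j\to1$ on compact sets.

Let $t\ge-R/2$ be real and let $|z|\le r_n$. Put $c=1+t/R\ge1/2$, and let $w$ be a square root of $c+z/R$ with $\operatorname{Re}w\ge0$. We have $|w-\sqrt c|\,|w+\sqrt c|=|z|/R$ and $|w+\sqrt c|\ge\max(\sqrt c,|w-\sqrt c|)$. Therefore
\[
|w-\sqrt c|\le\min\big(\sqrt2\,|z|/R,\sqrt{|z|/R}\big).
\]
Since $R\ge4r_{N_j}$, inequality \eqref{rk} yields $a|w-\sqrt c|\le4\pi n\le13n$. The mean value inequality for the cosine then gives
\begin{equation}\label{mv}
|(t+z)s_j(t+z)-ts_j(t)|\le3|z|e^{13n}.
\end{equation}
Taking $t=0$ we get $|s_j(z)|\le3e^{13n}$ for $|z|\le r_n$, whence $[s_j]_{14}\le3$. For $t\neq0$ we deduce
\begin{equation}\label{mv2}
|s_j(t+z)|\le2|s_j(t)|+6r_ne^{13n}/|t|\qquad(|z|\le r_n).
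\end{equation}
Indeed, if $|t+z|\le r_n$, then $|t|\le2r_n$ and the preceding bound applies. Otherwise $|t|\le2|t+z|$ and we use \eqref{mv}.

Now let $t=\mu-\lambda$, so that $t\ge-R/2$ and $|t|\ge1$. By \eqref{mv2} and $r_n\le n^2$, it suffices to prove $|s_j(t)|\le C|t|^{-1/4}$. We always have $|s_j(t)|\le L_j/|t|$. If $\mu\notin\Lambda_j$, then $L_j\le2^j\le\sqrt{2|t|}$ and we are done. If $\mu\in\Lambda_j$, then $t=iL_j$ with $0<|i|<N_j$. The argument of the sine in \eqref{sin} is then
\[
a\big(\sqrt{1+i/(4N_j)}-1\big)=\pi i+O(i^2/N_j).
\]
Hence $|s_j(t)|\le C\min(1/|i|,|i|/N_j)\le CN_j^{-1/2}\le C|t|^{-1/4}$, because $|t|\le4^j\le N_j^2$.
\end{proof}

That the identity plus a weighted shift, or a translation on a space of entire functions of slow growth, is hypercyclic goes back to Salas \cite{Sa} and to Chan and Shapiro \cite{CS}. We need the following quantitative form. Its proof follows the scheme of the frequent universality criterion \cite{BG,BGE}, and shares the return times among the targets by the dyadic labelling used by Ernst and Mouze \cite{EM}.

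\begin{proposition}\label{shift}
Let $v$ be regular and let $S$ be an operator on a Banach space $X$. Suppose that $(e_n)_{n\ge0}$ spans a dense subspace of $X$, that $\|e_n\|=O(n)$, and that
\[
Se_0=0,\qquad Se_n=w_ne_{n-1}\quad(n\ge1),
\]
where $w_n>0$ and $w_n/v_n\to+\infty$. Then $T=e^S$ is $(k/v_k)$-hypercyclic.
\end{proposition}

\begin{proof}
We may assume $v_1=1$. Put $x_n=e_n/(w_1\cdots w_n)$, so that $Sx_n=x_{n-1}$. Since $v_n^n\le v_1\cdots v_n$, the series $\sum(Mv_n)^n\|x_n\|$ converges for all $M>0$.

Let $f$ be entire, with Taylor coefficients in $\K$ and $[f]_A<+\infty$. Cauchy's inequality on $|z|=r_n$ gives $|f^{(n)}(0)|\le e^A(e^Av_n)^n[f]_A$, and this also holds for $n=0$. Thus
\[
Jf=\sum_{n\ge0}f^{(n)}(0)x_n
\]
satisfies $\|Jf\|\le C_A[f]_A$. For an integer $\mu\ge0$ we have
\begin{equation}\label{tr}
T^\mu Jf=\sum_{i\ge0}\sum_{l\ge0}f^{(i+l)}(0)\frac{\mu^l}{l!}x_i=\sum_{i\ge0}f^{(i)}(\mu)x_i.
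\end{equation}
The double series converges absolutely, because $v_{i+l}^{i+l}\le v_i^i$.

Let $P$ be a polynomial of degree at most $d$ with coefficients in $\K$. Then $[P]_1<+\infty$ and $[P(\cdot+t)]_1\le C_P|t|^d$ for $|t|\ge1$. For $\lambda\in\Lambda_j$ we set
\[
y_\lambda(P)=J\big((Ps_j^{4d+8})(\,\cdot-\lambda)\big).
\]
Lemma \ref{bump} and \eqref{tr} show that this vector is well defined and that, with a new constant $C_P$,
\begin{equation}\label{off}
\|T^\mu y_\lambda(P)\|\le C_P|\mu-\lambda|^{-2}\qquad(\mu\in\Lambda\cup\{0\},\ \mu\ne\lambda).
\end{equation}
They also give, by dominated convergence in the series defining $J$,
\begin{equation}\label{on}
T^\lambda y_\lambda(P)=J(Ps_j^{4d+8})\longrightarrow JP\qquad(\lambda\to+\infty).
\end{equation}

Choose polynomials $P_p$, $p\ge1$, such that $(JP_p)$ is dense in $X$. For $i\ge0$, let $\delta_i$ be the position of the lowest zero binary digit of $i$. In other words, $\delta_i=p$ means $i\equiv2^{p-1}-1\pmod{2^p}$. For $j\ge p$, the set $\Lambda_j^p=\{4^j+iL_j\in\Lambda_j:\delta_i=p\}$ has $2^{-p}N_j$ elements. Since $L_j\to+\infty$, we can choose $j_p\ge p$ so large that $\Lambda^p=\bigcup_{j\ge j_p}\Lambda_j^p$ satisfies
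\[
C_{P_p}\sum_{\lambda\in\Lambda^p,\ \lambda\ne\mu}|\mu-\lambda|^{-2}\le2^{-p}\qquad\text{for all }\mu\in\Lambda\cup\{0\}.
\]
The sets $\Lambda^p$ are pairwise disjoint. By \eqref{off} with $\mu=0$, the series $x=\sum_p\sum_{\lambda\in\Lambda^p}y_\lambda(P_p)$ converges absolutely. For $\mu\in\Lambda^q_j$ with $j\ge j_q$ we obtain
\[
\|T^\mu x-T^\mu y_\mu(P_q)\|\le\sum_{p\ge1}\min\Big(2^{-p},\,2C_{P_p}\sum_{t\ge L_j}t^{-2}\Big),
\]
and the right-hand side tends to $0$ as $j\to+\infty$.

Let $U$ be open and non-empty, and pick $q$ with $JP_q\in U$. By \eqref{on}, $N(x,U)$ contains $\Lambda_j^q$ for all large $j$. Given a large $k$, take the least $j$ with $4^j\ge r_{2^{q+1}k}$. Then $N_j>2^qk$, so $\Lambda_j^q$ has more than $k$ elements. The $k$th element of $N(x,U)$ is therefore at most $2\cdot4^j\le8r_{2^{q+1}k}\le8\cdot4^{q+1}r_k$.
\end{proof}

\section{Existence results}\label{s3}
The usual construction of a weighted shift on an arbitrary space requires summable weights. Square summable weights are enough if one works with long Euclidean blocks, as in the Dvoretzky--Rogers theorem. We obtain a dense span by a perturbation of the kind used by Davis and Johnson \cite{DJ}.

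\begin{lemma}\label{system}
Let $X$ be a separable infinite-dimensional Banach space, and let $I_1,I_2,\dots$ be consecutive non-empty finite intervals partitioning $\N\cup\{0\}$. There is a biorthogonal system $(e_n,f_n)_{n\ge0}$ in $X\times X^*$ such that $(e_n)$ spans a dense subspace, $\|f_n\|\le6$, and
\[
\Big\|\sum_{n\in I_j}c_ne_n\Big\|\le2j|c|\qquad(j\ge1,\ c\in\K^{I_j}).
\]
\end{lemma}

\begin{proof}
Let $(y_j)$ be a dense sequence in which each term occurs infinitely often. We first build a biorthogonal system $(u_n,f_n)$, one block at a time. At step $j$, let $F$ be the span of $y_1,\dots,y_j$ and of the vectors $u_n$ already chosen. Take a closed finite-codimensional subspace $Z$, annihilated by the functionals $f_n$ already chosen, such that $\|y\|\le2\|y+z\|$ for $y\in F$ and $z\in Z$. By Dvoretzky's theorem there are $u_n\in Z$, $n\in I_j$, with $|c|/2\le\|\sum c_nu_n\|\le|c|$. Their coordinate functionals, extended by $0$ on $F$, have norm at most $6$. We take Hahn--Banach extensions of them as $f_n$, $n\in I_j$.

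The sum in $z_j=y_j-\sum_nf_n(y_j)u_n$ is finite, and every $f_n$ vanishes at $z_j$. We set
\[
e_n=u_n+\frac{j}{\sqrt{\#I_j}}\,\frac{z_j}{1+\|z_j\|}\qquad(n\in I_j).
\]
Biorthogonality and the upper estimate are clear. The vector $(j\sqrt{\#I_j})^{-1}\sum_{n\in I_j}e_n$ lies within $1/j$ of $z_j/(1+\|z_j\|)$, and each $z_j$ occurs infinitely often. So the closed span of $(e_n)$ contains every $z_j$, hence every $u_n$, hence every $y_j$.
\end{proof}

\begin{proposition}\label{exist}
If $\sum(k/m_k)^2<+\infty$, then every separable infinite-dimensional Banach space supports an $(m_k)$-hypercyclic compact perturbation of the identity.
\end{proposition}

\begin{proof}
Lemma \ref{reg} gives a regular $v\in\ell^2$ with $k/v_k\le m_k$. Choose the intervals $I_j$ so that $\sum_jj^2(\sum_{n\in I_j}v_n^2)^{1/2}<+\infty$. With the system of Lemma \ref{system}, put
\[
Sx=\sum_{j\ge1}j\sum_{n\in I_j}v_nf_{n+1}(x)e_n.
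\]
The $j$th term has finite rank and norm at most $12j^2(\sum_{n\in I_j}v_n^2)^{1/2}$. Thus $S$ and $e^S-I$ are compact. Moreover $Se_0=0$ and $Se_{n+1}=jv_ne_n$ for $n\in I_j$. We conclude by Proposition \ref{shift}.
\end{proof}

On a complex space with a basis, the weights may tend to zero as slowly as we wish. The extremal argument below is the one behind Lozanovskii's factorization \cite{Lo}. It does not need unconditionality.

\begin{lemma}\label{cyc}
Let $E$ be a complex normed space with a basis $b_0,\dots,b_{d-1}$ whose interval projections have norm one. Let $Db_l=e^{2\pi il/d}b_l$. Then $\|D^p\|\le1+2\pi|p|$ for $p\in\mathbb Z$. Moreover there are $u\in E$ and $f\in E^*$, of norm at most one, such that $(D^{-p}u)_{0\le p<d}$ is a basis of $E$, $f(u)=1$, and $f(D^{-p}u)=0$ for $0<p<d$.
\end{lemma}

\begin{proof}
The bound on $\|D^p\|$ follows by Abel summation. Let $u=\sum u_lb_l$ maximize $\prod|u_l|$ on the unit ball. No $u_l$ vanishes, and we put $f(\sum y_lb_l)=\frac1d\sum y_l/u_l$. If $\|y\|\le1$, then $\prod_l|1+t(y_l/u_l-1)|\le1$ for $0\le t\le1$. Differentiating at $0$ gives $\operatorname{Re}f(y)\le1$, so $\|f\|\le1$. The remaining assertions follow from the orthogonality of the characters of $\mathbb Z/d\mathbb Z$.
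\end{proof}

\begin{theorem}\label{basis}
Every infinite-dimensional complex Banach space with a Schauder basis supports an $(m_k)$-hypercyclic operator if and only if $k/m_k\to0$. Every such space supports an $\Omega_\varphi$-hypercyclic operator for each $\varphi\in\Psi$.
\end{theorem}

\begin{proof}
Assume $k/m_k\to0$, and take $v$ regular with $k/v_k\le m_k$. Renorm the space so that the interval projections of its basis $(b_n)_{n\ge0}$ have norm one. Choose consecutive intervals $I_j$ such that $v_n\le4^{-j}$ for $n\in I_j$, $j\ge2$. Lemma \ref{cyc}, applied to $E_j=\spa(b_n:n\in I_j)$, provides $D_j$, $u_j$ and $f_j$.

For $n=\min I_j+p\in I_j$, put $e_n=D_j^{-p}u_j$. These vectors span a dense subspace and $\|e_n\|\le1+2\pi n$. The last vector of the $j$th block is $D_ju_j$. With the convention $D_0u_0=0$, define
\[
Sy=2^{-j}\big(D_jy+f_j(y)(D_{j-1}u_{j-1}-D_ju_j)\big)\qquad(y\in E_j).
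\]
Since $\|S|_{E_j}\|\le24\cdot2^{-j}$, this defines a compact operator. We have $Se_0=0$ and $Se_n=2^{-j}e_{n-1}$ for $n\in I_j$, $n\ge1$. By Proposition \ref{shift}, $e^S$ is $(m_k)$-hypercyclic. The statement about $\varphi$ now follows from Lemma \ref{phi}(1).

If $k/m_k\not\to0$, every $(m_k)$-hypercyclic operator is $\mathcal U$-frequently hypercyclic. By Theorem \ref{shk} there is no such operator on the complex space of Gowers and Maurey \cite{GoMa}, which is hereditarily indecomposable and has a basis.
\end{proof}

\section{An estimate for $2$-summing perturbations}\label{s4}
Recall that an operator $S$ is \textit{$2$-summing} if
\[
\sum\|Sx_i\|^2\le c^2\sup_{\|f\|\le1}\sum|f(x_i)|^2
\]
for some $c$ and all finite families $(x_i)$. The least such $c$ is denoted by $\pi_2(S)$. We shall use the following classical bound \cite[Chapter V, Theorem 5.1]{GK}. If $V$ is a quasinilpotent trace class operator on a complex Hilbert space, with singular values $\sigma_i(V)$, then
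\begin{equation}\label{res}
\|(I-zV)^{-1}\|\le\prod_i\big(1+|z|\sigma_i(V)\big)\qquad(z\in\mathbb C).
\end{equation}

\begin{lemma}\label{powers}
Let $L$ be a quasinilpotent $2$-summing operator on a complex Banach space. There is a regular $v\in\ell^2$ with $\|L^n\|\le v_n^n$ for all $n\ge1$.
\end{lemma}

\begin{proof}
By Pietsch's theorem, $L=BA$, where $A$ is a $2$-summing operator into a Hilbert space. The operator $Q=AB$ is Hilbert--Schmidt and quasinilpotent, and $L^{n+1}=BQ^nA$. Let $a\in\ell^2$ be a regular majorant of $(\sigma_i(Q))$. Horn's inequalities give $\prod_{i\le m}\sigma_i(Q^3)\le\prod_{i\le m}a_i^3$ for all $m$, and the function $s\mapsto\log(1+te^s)$ is convex and increasing. So \eqref{res} and Cauchy's inequality yield
\[
\|Q^{3n}\|\le t^{-n}\prod_i(1+ta_i^3)\qquad(t>0).
\]
We take $t=u_n^{-3}$, where $u_n^3=\max\big(a_n^3,\frac1n\sum_{i>n}a_i^3\big)$. The factors with $i>n$ have product at most $e^n$. For $i\le n$ we have $1+ta_i^3\le2(n/i)^3$, so these factors have product at most $(2e^3)^n$. Hence $\|Q^{3n}\|\le(5u_n)^{3n}$.

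The sequence $u$ is non-increasing. It belongs to $\ell^2$ by condensation, since
\[
\sum_j2^j\Big(2^{-j}\sum_{l\ge j}2^la_{2^l}^3\Big)^{2/3}\le\sum_j2^{j/3}\sum_{l\ge j}2^{2l/3}a_{2^l}^2\le C\sum_l2^la_{2^l}^2<+\infty.
\]
Let $b\in\ell^2$ be a regular majorant of $u$. Write $n=3m+r$ with $m\ge1$ and $1\le r\le3$. Then $\|L^n\|\le C(5b_m)^{3m}$, while $b_m\le6b_n$ and $b_n\ge b_1/n$. Thus $\|L^n\|\le(Cb_n)^n$, and a large multiple of $b$ is as required.
\end{proof}

Turning returns into zeros of an entire function, and counting them by Jensen's formula, is the method of Shkarin \cite{Sh}. Combined with Lemma \ref{powers}, it gives the exact counterpart of Proposition \ref{exist}.

\begin{proposition}\label{thin}
Let $T=\lambda I+S$, with $\lambda\in\K$ and $S$ a $2$-summing operator on an infinite-dimensional Banach space $X$. Let $x$ be hypercyclic for $T$. There is a non-empty open set $U$ such that the increasing enumeration $(n_k)$ of $N(x,U)$ satisfies $\sum(k/n_k)^2<+\infty$.
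\end{proposition}

\begin{proof}
In the real case, spectral notions refer to the complexification. The adjoint of $T$ has no eigenvalue: if $T^*f=\mu f$ with $f\ne0$, the numbers $|f(T^nx)|=|\mu|^n|f(x)|$ cannot be dense in $[0,+\infty)$. The operator $S^2$ factors through a Hilbert--Schmidt operator, so it is compact. A non-zero point of the spectrum of $S$ would thus be an eigenvalue of $S^*$. Hence $S$ is quasinilpotent. It follows that $|\lambda|=1$, since otherwise $\|T^nx\|$ would tend to $0$ or to $+\infty$.

So $T=\lambda e^L$, where $L=\log(I+S/\lambda)$ is quasinilpotent and $2$-summing. Let $v$ be given by Lemma \ref{powers}. Choose $f\in X^*\setminus\{0\}$ with $f(x)=0$, and consider the entire functions
\[
F(z)=f(e^{zL}x),\qquad G(z)=F(z)\overline{F(\bar z)}-1.
\]
For $n\le k$ we have $(v_n/v_k)^n\le(k/n)^n\le e^k$, and for $n>k$ we have $v_n\le v_k$. Thus, for $|z|\le k/v_k$,
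\[
|F(z)|\le C\sum_n\frac{k^n}{n!}\Big(\frac{v_n}{v_k}\Big)^n\le Ce^{2k}.
\]
As $G(0)=-1$, Jensen's formula provides an integer $l$ such that, for all $k$, $G$ has fewer than $lk$ zeros in the disc $|z|\le k/(ev_k)$.

The open set $U=\{y\in X:|f(y)|<1<|f(Ty)|\}$ is non-empty, because $f$ and $T^*f$ are linearly independent. The function $G$ is real on $\mathbb R$, and $G(n)=|f(T^nx)|^2-1$. So $G$ vanishes in each interval $(n_i,n_i+1)$. Hence $2n_{lk}\ge n_{lk}+1>k/(ev_k)$. We conclude that $i/n_i\le4el\,v_k$ for $lk\le i<l(k+1)$, and $v\in\ell^2$.
\end{proof}

\section{A Banach space on which every dense orbit has a thin return set}\label{s5}
To finish, we need a separable space on which every operator has the form considered in Proposition \ref{thin}. The scalar-plus-compact property of the Argyros--Haydon space \cite{AH} is not enough, as Theorem \ref{basis} shows. We use Kislyakov's pushouts along Euclidean subspaces of $L^1$ \cite{Ki}, iterated as in Pisier's construction \cite{Pi}. We enlarge a space and a space of functionals on it at the same time, so that the tensor identities produced along the way can be tested against any operator.

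In this section $\Omega$ denotes a finite set with a measure of full support and total mass at most $2$. The duality between $L^1(\Omega)$ and $L^\infty(\Omega)$ is $\int gh$. The subspaces $H\subset L^2(\Omega)$ that we consider are spanned by real functions, and $P_H$ is the orthogonal projection onto $H$.

By the theorem of Kashin \cite{Ka}, in the form given by Szarek \cite{Sz}, there is $\kappa_0\ge5$ with the following property. For the uniform probability on $3m$ points, a uniformly distributed real subspace of dimension $2m$ satisfies $\|h\|_2\le\frac12\kappa_0\|h\|_1$ with probability greater than $1/2$. Rotating a coordinate decomposition at random, we get over $\K$ an orthogonal decomposition of this $L^2$ space into three $m$-dimensional subspaces $\Gamma,\Gamma^+,\Gamma^-$ such that
\begin{equation}\label{kash}
\|h\|_2\le\kappa_0\|h\|_1\qquad\text{on }\Gamma\oplus\Gamma^+\text{ and on }\Gamma\oplus\Gamma^-.
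\end{equation}
We fix the constants
\[
\kappa=3\kappa_0,\qquad\theta=\frac1{400\kappa},\qquad t=\frac6\theta,\qquad K=t+\kappa,\qquad\eta=\frac{\theta}{\kappa K}.
\]
We say that $H$ is \textit{Euclidean} if $\|h\|_2\le\kappa\|h\|_1$ on $H$. In that case the Hahn--Banach theorem shows that
\begin{equation}\label{lift}
\text{each }h\in H\text{ equals }P_Hg\text{ for some }g\text{ with }\|g\|_\infty\le\kappa\|h\|_2.
\end{equation}
Let $\eps_i$ be the coordinate functions on the cube $\{-1,1\}^m$, endowed with the uniform probability. For $\xi=\sum c_i\eps_i$ with $|c|\le1$, we have
\begin{equation}\label{four}
\E|\xi|^4\le3,\qquad\text{hence}\qquad\E\big(|\xi|^2\mathbf 1_{|\xi|>s}\big)\le3/s^2\quad(s>0).
\end{equation}
In particular, by H\"older's inequality, $\spa(\eps_i)$ is Euclidean.

\begin{definition}
A finite-dimensional normed space $E$ is \textit{tame} if the following holds. Whenever $f_1,\dots,f_m\in E^*$ satisfy $\sum|f_i(x)|^2\le\|x\|^2$ on $E$, and $\xi=\sum\eps_if_i$, there is a map $\beta:\{-1,1\}^m\to E^*$ with $\|\beta\|\le K$ pointwise and
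\[
\big(\E|\beta(x)-\xi(x)|^2\big)^{1/2}\le\tfrac14\|x\|\qquad(x\in E).
\]
\end{definition}

Let $H\subset L^2(\Omega)$ be Euclidean, and let $u:H\to E$ be linear with $\|uh\|\le\eta\|h\|_2$. The corresponding \textit{pushout} of $E$ is
\[
E[u]=\big(E\oplus_1L^1(\Omega)\big)\big/\{(-uh,h):h\in H\}.
\]
Since $\eta\kappa\le1$, the natural map $E\to E[u]$ is an isometric embedding. The choice $H=\{0\}$ gives $E\oplus_1L^1(\Omega)$.

\begin{lemma}\label{push}
Every pushout of a tame space is tame.
\end{lemma}

\begin{proof}
Let $D:E^*\to H$ be defined by $\int(Df)h=f(uh)$, so that $\|D\|\le\eta$. The dual of $E[u]$ is
\[
\{(f,g)\in E^*\oplus_\infty L^\infty(\Omega):\ P_Hg=Df\}.
\]
For $f_i$, $\xi$, $\beta$ as in the definition of tameness of $E$, the definition of $\pi_2$ gives $\E\|D(\beta-\xi)\|_2^2\le\pi_2(D)^2/16$. Hence
\[
\Big(\sum\|Df_i\|_2^2\Big)^{1/2}=(\E\|D\xi\|_2^2)^{1/2}\le K\eta+\tfrac14\pi_2(D).
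\]
Taking the supremum, we obtain $\pi_2(D)\le\frac43K\eta\le2\theta$.

Now let $\xi=(\xi_0,\xi_1)$ be a sum as in the definition, for the space $E[u]$. Tameness of $E$ provides a map $\beta_0$ for $\xi_0$. For each $\omega\in\Omega$, the sum $\xi_1(\omega)$ satisfies \eqref{four}. Put $\xi_1'=\xi_1\mathbf 1_{|\xi_1|\le t}$ and
\[
\Delta=D\beta_0-P_H\xi_1'=D(\beta_0-\xi_0)+P_H(\xi_1-\xi_1').
\]
Then $(\E\|\Delta\|_2^2)^{1/2}\le\theta/2+\sqrt6/t\le\theta$. So the event $\mathcal B=\{\|\Delta\|_2>1\}$ has probability at most $\theta^2$.

We define $\beta_1$ by means of \eqref{lift}. Outside $\mathcal B$, let $\beta_1=\xi_1'+g$, where $P_Hg=\Delta$ and $\|g\|_\infty\le\kappa\|\Delta\|_2$. On $\mathcal B$, choose $\beta_1$ with $P_H\beta_1=D\beta_0$ and $\|\beta_1\|_\infty\le\kappa\eta K\le1$. In both cases $\beta=(\beta_0,\beta_1)$ lies in $E[u]^*$ and has norm at most $K$. For each $\omega$, using \eqref{four} and H\"older's inequality on $\mathcal B$, we get
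\[
\big(\E|\beta_1(\omega)-\xi_1(\omega)|^2\big)^{1/2}\le\frac{\sqrt3}t+\kappa\theta+(1+3^{1/4})\sqrt\theta\le\frac14.
\]
Thus the required estimate holds on the unit ball of $E$ and at the normalized point masses of $L^1(\Omega)$. The unit ball of $E[u]$ is the absolutely convex hull of their images, so the proof is complete.
\end{proof}

Observe that, for a subspace $Z\subset E$, the quotient $E[u]/Z$ is isometric to a pushout of $E/Z$. Therefore
\begin{equation}\label{persist}
\text{if $E/Z$ is tame, then so is $E[u]/Z$.}
\end{equation}
In the next lemma, the idea of coupling Walsh functions with new Rademacher functions is borrowed from Krivine's infinite-dimensional version of Kashin's decomposition \cite{Kr}.

\begin{lemma}\label{gadget}
Let $N,d\ge1$. There are a set $\Omega$ and an orthogonal decomposition $L^2(\Omega)=R\oplus W^+\oplus W^-$ with $\dim R=N$ such that, for each choice of sign:
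\begin{enumerate}
\item the space $H^\pm=R\oplus W^\pm$ is Euclidean;
\item if $E$ is tame and $\dim E\le d$, then every contraction $b:E\to R$ can be written $b=P_{H^\pm}\beta$, with $\beta:E\to L^\infty(\Omega)$ linear and $\|\beta\|\le3K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $p_0=N$, $p_{l+1}=N+2^{p_l}$, $n=p_d$ and $M=N+2^n-n>n$. Let $\Omega$ be the disjoint union of the probability spaces $\Omega_0=\{-1,1\}^n$ and $\Omega_1$, where $\Omega_1$ has $3(M-n)$ points of equal mass. Functions on either part are extended by $0$.

Write $L^2(\Omega_1)=\Gamma\oplus\Gamma^+\oplus\Gamma^-$ as in \eqref{kash}. We continue the list $\eps_1,\dots,\eps_n$ with a real orthonormal basis $\eps_{n+1},\dots,\eps_M$ of $\Gamma$. Let $\chi_{N+1},\dots,\chi_M$ be the Walsh functions on $\Omega_0$ other than $\eps_1,\dots,\eps_n$, including the constant. We order them so that, for each $p$, those depending only on the first $p$ variables come first. Define
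\[
R=\spa(\eps_1,\dots,\eps_N),\qquad W^\pm=\spa(\eps_i\pm\chi_i:\ N<i\le M)\oplus\Gamma^\pm.
\]
These three spaces form an orthogonal decomposition of $L^2(\Omega)$.

(1) Let $h\in H^\pm$. Denote its restrictions to $\Omega_0$, $\Omega_1$ by $h_0$, $h_1$, and its projection onto $\spa(\eps_1,\dots,\eps_n)$ by $\rho$. The coefficients of $h$ on $\eps_i$ and $\chi_i$ have the same modulus, so $\|h\|_2\le\sqrt2(\|\rho\|_2+\|h_1\|_2)$. By \eqref{kash}, $\|h_1\|_2\le\kappa_0\|h_1\|_1$. We split the integral $\|\rho\|_2^2=\int h_0\bar\rho$ at the level $|\rho|=5\|\rho\|_2$, and \eqref{four} gives $\|\rho\|_2\le5\|h_0\|_1+\frac{\sqrt3}5\|h\|_2$. Hence $\|h\|_2\le\sqrt2\kappa_0\|h\|_1+\frac12\|h\|_2$, which proves (1).

(2) Write $P=P_{H^\pm}$. Define $\Pi:L^2(\Omega_0)\to L^2(\Omega)$ by $\Pi\eps_i=\eps_i$ and $\Pi\chi_i=\pm\eps_i$. Then $\|\Pi\|\le\sqrt2$, and $P\Pi=P$ on $L^2(\Omega_0)$ because $\Pi\chi_i-\chi_i\in W^\mp$.

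Starting from $\rho_0=b$, we construct operators $\rho_l:E\to\spa(\eps_1,\dots,\eps_{p_l})$, $l\le d$, of norm at most $2^{-l}$. Given $\rho_l$ with $l<d$, tameness provides an operator $\beta_l$ from $E$ to the functions of the first $p_l$ variables such that
\[
\|\beta_lx\|_\infty\le2^{-l}K\|x\|,\qquad\|\rho_lx-\beta_lx\|_2\le2^{-l-2}\|x\|.
\]
We put $\rho_{l+1}=\Pi(\rho_l-\beta_l)$. It has the required norm, and the required range by the ordering of the $\chi_i$. Since $P\rho_l=P\beta_l+P\rho_{l+1}$, we obtain $b=P(\beta_0+\dots+\beta_{d-1})+P\rho_d$. Applying \eqref{lift} on an Auerbach basis of $E$, we write $P\rho_d=P\beta_d$ with $\beta_d:E\to L^\infty(\Omega)$ of norm at most $\kappa d2^{-d}\le K$. It remains to take $\beta=\beta_0+\dots+\beta_d$.
\end{proof}

A \textit{pair} $(E,F)$ consists of two tame spaces and a bilinear form $\langle\cdot,\cdot\rangle$ on $E\times F$ of norm at most one, possibly degenerate. An \textit{extension} of it is a pair $(E',F')$ whose spaces are obtained from $E$ and $F$ by finitely many pushouts, and whose form extends the given one.

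Let $(e_i)$ now be the canonical basis of $\ell^2_N$. Two operators $B:\ell^2_N\to E$ and $A:\ell^2_N\to F$ are \textit{orthogonal} if $\langle Be_i,Ae_l\rangle=0$ for all $i,l$. We write
\[
B\odot A=\sum_{i=1}^NBe_i\otimes Ae_i,
\]
and $\|\cdot\|_\pi$ denotes the projective tensor norm. This norm cannot increase when we pass to an extension.

\begin{lemma}\label{kill}
Let $(E,F)$ be a pair and let $B$, $A$ be orthogonal contractions. In some extension of $(E,F)$ we have $\|B\odot A\|_\pi\le8\eta^{-4}$.
\end{lemma}

\begin{proof}
We first assume that $E/\ran B$ and $F/\ran A$ are tame, and we obtain the bound $2\eta^{-2}$. Apply Lemma \ref{gadget} with $d\ge\dim E,\dim F$, and identify $\ell^2_N$ with $R$ through a real orthonormal basis. The maps
\[
y\mapsto\sum_i\langle Be_i,y\rangle e_i\qquad\text{and}\qquad x\mapsto\sum_i\langle x,Ae_i\rangle e_i
\]
are contractions into $R$, which vanish on $\ran A$ and on $\ran B$ respectively. We apply Lemma \ref{gadget}(2) on the two quotients. This yields $\beta:F\to L^\infty(\Omega)$ and $\alpha:E\to L^\infty(\Omega)$, of norm at most $3K$, with $\beta A=0$, $\alpha B=0$ and
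\[
\int h\,\beta y=\langle BP_Rh,y\rangle\quad(h\in H^+),\qquad\int h\,\alpha x=\langle x,AP_Rh\rangle\quad(h\in H^-).
\]
Let $E'=E[\eta BP_R|_{H^+}]$ and $F'=F[\eta AP_R|_{H^-}]$. On $(E\oplus_1L^1(\Omega))\times(F\oplus_1L^1(\Omega))$ we consider
\[
\langle(x,g),(y,g')\rangle=\langle x,y\rangle+\eta\int g\,\beta y+\eta\int g'\,\alpha x.
\]
This form has norm at most one, since $3K\eta\le1$. By the identities above, it vanishes if $(x,g)=(-\eta BP_Rh,h)$ with $h\in H^+$, or if $(y,g')=(-\eta AP_Rh,h)$ with $h\in H^-$. It therefore passes to the quotients and makes $(E',F')$ an extension.

Let $j_E:L^1(\Omega)\to E'$ and $j_F:L^1(\Omega)\to F'$ be the natural contractions. The tensor $\sum_gg\otimes g$, where $g$ runs through a real orthonormal basis of $L^2(\Omega)$, does not depend on this basis. Using normalized indicators of points, we see that its projective norm in $L^1(\Omega)\otimes L^1(\Omega)$ is at most the mass of $\Omega$, hence at most $2$. Now use a basis adapted to $R\oplus W^+\oplus W^-$. Since $j_E$ vanishes on $W^+$ and $j_F$ vanishes on $W^-$, the image of the tensor under $j_E\otimes j_F$ is $\eta^2B\odot A$. This gives the bound $2\eta^{-2}$.

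In the general case, we add an $\ell^1$-summand $L^1(\{-1,1\}^N)$ to each of $E$ and $F$, and extend the form by zero. Let $\iota c=\sum c_i\eps_i$, in either new summand, and put
\[
B_\pm=\tfrac12(\eta B\pm\iota),\qquad A_\pm=\tfrac12(\eta A\pm\iota).
\]
These are contractions, and each of $B_+,B_-$ is orthogonal to each of $A_+,A_-$. The quotients of the enlarged spaces by $\ran B_\pm$ and $\ran A_\pm$ are pushouts of $E$ and $F$, so they are tame. By \eqref{persist} this remains true in further extensions. We can thus apply the first case four times in a row. We conclude with the identity $\eta^2B\odot A=\sum_{\sigma,\sigma'\in\{+,-\}}B_\sigma\odot A_{\sigma'}$.
\end{proof}

We can now define the space. Put $C_1=8\eta^{-4}+1$ and $E_1=F_1=\{0\}$. We pass from $(E_n,F_n)$ to an extension $(E_{n+1},F_{n+1})$ in three steps.
\begin{enumerate}
\item[(a)] For each point of a finite $\frac12$-net of the unit sphere of $E_n$, we add a one-dimensional $\ell^1$-summand to $F_n$. Its unit vector acts on $E_n$ as a norming functional of that point.
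\item[(b)] We add the $\ell^1$-summand $L^1(\{-1,1\}^n)$ to the first space, and the $\ell^1$-summand $\ell^1_n$, with basis $(f_i^n)$, to the second. They are orthogonal to the previous spaces, and $\langle g,f_i^n\rangle=\int g\eps_i$. We denote by $\xi^n_i$ the copy of $\eps_i$ in the first space.
\item[(c)] The tensors $B\odot A$, where $B:\ell^2_n\to E_n$ and $A:\ell^2_n\to F_n$ are orthogonal contractions, form a compact set. We apply Lemma \ref{kill} successively to the elements of a finite $1$-net of this set for $\|\cdot\|_\pi$. All these tensors then have projective norm at most $C_1$ in $E_{n+1}\otimes F_{n+1}$.
\end{enumerate}
Let $X$ be the completion of $\bigcup E_n$ and let $Y=\bigcup F_n$. The space $X$ is separable, and infinite-dimensional by (b). The form extends to $X\times Y$, and (a) gives
\begin{equation}\label{norming}
\|x\|\le2\sup\{|\langle x,y\rangle|:\ y\in Y,\ \|y\|\le1\}\qquad(x\in X).
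\end{equation}

\begin{proposition}\label{space}
For every operator $T$ on $X$, there is $\lambda\in\K$ such that $T-\lambda I$ is $2$-summing.
\end{proposition}

\begin{proof}
We may assume $\|T\|\le1$. For $B:\ell^2_N\to\bigcup E_n$ and $A:\ell^2_N\to Y$, set
\[
\tau(B,A)=\sum_i\langle TBe_i,Ae_i\rangle.
\]
This is the value at $B\odot A$ of the bilinear form $(x,y)\mapsto\langle Tx,y\rangle$, whose norm is at most one. Extending $B$ and $A$ by zero to $\ell^2_n$ for a large $n$, we deduce from (c) that
\begin{equation}\label{tau}
|\tau(B,A)|\le C_1\|B\|\,\|A\|\qquad\text{whenever $B$ and $A$ are orthogonal.}
\end{equation}

Let us choose $\lambda$. Put $M^n_{pq}=\langle T\xi_p^n,f_q^n\rangle$. Since $\|\sum c_p\xi_p^n\|\le|c|$, we have $\sum_p|M^n_{pq}|^2\le1$ for each $q$. Let $\lambda$ be a point in the support of a weak$^*$ cluster point of the empirical distributions of the diagonals $(M^n_{pp})_{p\le n}$.

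Fix $N\in\N$ and $\gamma>0$. For some $c>0$ and infinitely many $n$, at least $cn$ indices $p$ satisfy $|M^n_{pp}-\lambda|<\gamma$. On the other hand, at most $n/\gamma^2$ entries of $M^n$ have modulus greater than $\gamma$. For a random set of $N$ of these indices, the expected number of such entries off the diagonal of the corresponding submatrix is therefore $O(1/n)$. So, for arbitrarily large $n$, the system $(\xi_p^n,f_p^n)$ has a subsystem $(\xi_p,f_p)_{p\le N}$ with
\begin{equation}\label{scalar}
|\langle(T-\lambda I)\xi_p,f_q\rangle|\le\gamma\qquad(1\le p,q\le N).
\end{equation}

Now let $x_1,\dots,x_N\in E_m$ be such that $B:e_i\mapsto x_i$ is a contraction. Let $y_1,\dots,y_N\in F_m$ satisfy $\sum\|y_i\|^2\le1$, so that $A:e_i\mapsto y_i$ is a contraction too. The matrix $G_{il}=\langle x_l,y_i\rangle$ satisfies $\sum_{i,l}|G_{il}|^2\le1$. We write its singular value decomposition as $G_{il}=\sum_pU_{ip}\sigma_pV_{pl}$, where $U,V$ are unitary matrices over $\K$ and $\sum\sigma_p^2\le1$. Take a subsystem satisfying \eqref{scalar} with $n\ge m$, and define
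\[
B'e_l=\sum_pV_{pl}\xi_p,\qquad A'e_i=\sum_pU_{ip}\sigma_pf_p.
\]
Then $B'$ is a contraction, and so is $A'$ by the Cauchy--Schwarz inequality. Moreover $\langle B'e_l,A'e_i\rangle=G_{il}$. By (b), $B$ is orthogonal to $A'$ and $B'$ is orthogonal to $A$. Consequently $B-B'$ is orthogonal to $A+A'$, and \eqref{tau} gives
\[
|\tau(B,A)-\tau(B',A')|=|\tau(B-B',A+A')-\tau(B,A')+\tau(B',A)|\le6C_1.
\]
By \eqref{scalar}, $|\tau(B',A')-\lambda\sum_iG_{ii}|\le N^3\gamma$. Letting $\gamma\to0$, we obtain
\[
\Big|\sum_i\langle(T-\lambda I)x_i,y_i\rangle\Big|\le6C_1.
\]
The integer $m$ can be taken arbitrarily large. So we may take the supremum over all such families $(y_i)$ in $Y$, and \eqref{norming} yields $(\sum\|(T-\lambda I)x_i\|^2)^{1/2}\le12C_1$. Since $\|B\|^2=\sup_{\|f\|\le1}\sum|f(x_i)|^2$ and $\bigcup E_n$ is dense, this means that $\pi_2(T-\lambda I)\le12C_1$.
\end{proof}

Putting everything together, we obtain the answer to Shkarin's question.

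\begin{theorem}\label{main}
Let $\K=\mathbb R$ or $\mathbb C$, let $\varphi\in\Psi$, and let $(m_k)$ be an increasing sequence of positive numbers.
\begin{enumerate}
\item Every separable infinite-dimensional Banach space over $\K$ supports an $\Omega_\varphi$-hypercyclic operator if and only if $\sum_n\varphi_n^{3/2}=+\infty$.
\item Every separable infinite-dimensional Banach space over $\K$ supports an $(m_k)$-hypercyclic operator if and only if $\sum_k(k/m_k)^2<+\infty$.
\end{enumerate}
When the condition holds, the operator can be chosen to be a compact perturbation of the identity. A single space serves as a counterexample in all the other cases.
\end{theorem}

\begin{proof}
Sufficiency in (2) is Proposition \ref{exist}. Together with Lemma \ref{phi}(1), it gives sufficiency in (1).

Conversely, let $X$ be the space constructed above, and let $x$ be a hypercyclic vector for an operator on $X$. By Propositions \ref{space} and \ref{thin}, there is a non-empty open set $U$ such that the enumeration $(n_k)$ of $N(x,U)$ satisfies $\sum(k/n_k)^2<+\infty$. If $n_k=O(m_k)$, then $\sum(k/m_k)^2<+\infty$. If $\sum\varphi_{n_k}=+\infty$, then $\sum\varphi_n^{3/2}=+\infty$ by Lemma \ref{phi}(2).
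\end{proof}

\begin{remark}
The criteria also decide the logarithmic corrections at the critical exponents. A sequence $\varphi_n\sim n^{-2/3}(\log n)^{-s}$ is possible on all spaces if and only if $s\le2/3$, and $m_k\sim k^{3/2}(\log k)^s$ if and only if $s>1/2$. Theorem \ref{basis} uses complex scalars in Lemma \ref{cyc}, and we make no claim about its real analogue.
\end{remark}

\end{document}
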